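# The invariant subset problem on $\ell_p$ and on every separable space containing it as a complemented subspace

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a real or complex separable Banach space containing a complemented copy of $\ell_p$, $1\le p<\infty$, or of $c_0$. We construct an invertible operator on $X$ under which every non-zero vector has a dense orbit. In particular, the invariant subspace problem and the invariant subset problem have negative answers on every $\ell_p$ with $p<\infty$. The proof also covers Tsirelson's space and all superreflexive spaces with a symmetric basis.

## 1. Introduction

Extending work of Hájek and Smith [14], Augé [5] showed that every separable infinite-dimensional Banach space carries an operator for which the vectors with orbit tending to infinity form a non-dense set with non-empty interior. The problem behind this study of orbits, recalled at the start of his paper, is the *invariant subset problem*: on which spaces is there an operator with no non-trivial closed invariant set? Equivalently, on which spaces can every non-zero orbit be dense? Such an operator has, in particular, no non-trivial closed invariant subspace.

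The best previous results known to me are the following.

* **Non-reflexive spaces.** Enflo [11] and Read constructed operators without invariant subspaces. Read [18] constructed an operator on $\ell_1$ without invariant subsets. Grivaux and Roginskaya [13] did so on a large class of non-reflexive spaces, including $c_0$.
* **Hilbert space.** In December 2026, Claude (Anthropic) [10] constructed an operator on $\ell_2$ without invariant subspaces. See Badea [6] for real and quasinilpotent versions. Badea, Calderaro, Noor and Viana Reis [7] report that the invariant subset problem on Hilbert space has also been solved, with a Lean formalisation and a written proof forthcoming. I have not seen that proof and claim no priority for Hilbert space.
* **Other reflexive spaces.** Mathur and Gupta [16] adapted [10] to obtain operators without invariant *subspaces* on the complex non-atomic spaces $L_p$, $1<p<\infty$.
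* **Obstructions.** There are separable infinite-dimensional spaces, even reflexive ones, on which every operator has a non-trivial invariant subspace [3, 4]. So some hypothesis on the space is necessary.

These results leave open even the subspace problem on $\ell_p$ for $1<p<\infty$, $p\ne2$.

Let $E$ be a space with a normalized 1-unconditional basis $(e_i)$. We write $(\bigoplus_i X_i)_E$ for the space of sequences $x_i\in X_i$ such that $\sum\|x_i\|e_i$ converges in $E$, normed by the norm of that sum.

**Theorem 1.** *Let $X$ be a separable Banach space over $\mathbb K=\mathbb R$ or $\mathbb C$. Suppose that $X$ has a complemented subspace isomorphic to*
$$\Big(\bigoplus_i\ell_r^{n_i}\Big)_E,\qquad 1\le r\le\infty,\quad \sup_i n_i=\infty, \tag{H}$$
*for some $E$ as above. Then there is a quasinilpotent operator $Q$ on $X$ such that, for $T=e^Q$ and every $\xi\neq0$, both $\{T^n\xi:n\ge0\}$ and $\{T^{-n}\xi:n\ge0\}$ are dense in $X$. If $X$ is reflexive, $T^*$ has the same property.*

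**Corollary 2.** *Each of the following infinite-dimensional spaces carries an operator with no non-trivial closed invariant subset.*

1. *Every separable space containing a complemented copy of $\ell_p$, $1\le p<\infty$, or a copy of $c_0$. This includes $\ell_p$, the separable spaces $L_p(\mu)$ and $C(K)$, the Hardy spaces $H^p$, the disc algebra and the Schatten classes.*
2. *Every closed subspace of $\ell_p$, $1\le p<\infty$, and of $L_p[0,1]$, $2\le p<\infty$.*
3. *Every superreflexive space with a symmetric basis.*
4. *Tsirelson's space and its dual.*

To my knowledge, these are the first operators without invariant subspaces on $\ell_p$, $1<p<\infty$, $p\neq2$. They also appear to be the first operators without invariant subsets on any reflexive space not isomorphic to Hilbert space.

### The method

The construction of [10] uses a tower of nilpotent matrices. At each level, every vector is split between two copies of the preceding space. The argument needs operators acting independently on all these copies to be uniformly bounded, and this leads to a non-atomic $L_p$.

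We keep the splitting step, but norm a vector by its successive *increments* along the tower. This gives a space of the form (H). Operators acting independently on the copies need no longer be uniformly bounded. However, they remain bounded on tails, and *non-linear Lipschitz maps* act on increments with no loss. We therefore carry Lipschitz maps $v\mapsto p_v(t)v$ up the tower, where the polynomial $p_v$ depends on $v$. A division lemma supplies such maps with well-controlled Lipschitz constants.

A second finite-dimensional step makes powers of $T$ approximate prescribed polynomials in $Q$ in the strong operator topology. This way of turning cyclic vectors into vectors with dense orbit goes back to Read [18] and Grivaux–Roginskaya [12]. As in [5], a bounded biorthogonal system handles the part of $X$ about which nothing is assumed.

The only non-elementary result used in the proof of Theorem 1 is the following.

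**Ovsepian–Pełczyński theorem [17].** *Every separable infinite-dimensional Banach space $Y$ has a biorthogonal system $(y_n,y_n^*)_{n\ge1}$ with $\|y_n\|=1$ and $\sup\|y_n^*\|<\infty$, such that the $y_n$ span a dense subspace and the $y_n^*$ separate points.*

It follows that $y_n^*(y)\to0$ for every $y\in Y$.

## 2. Finite-dimensional steps

Fix $r$ as in (H). A *coordinate space* is a space $\ell_r^d$ over $\mathbb K$, and direct sums of coordinate spaces are $\ell_r$-sums. We write $|\cdot|$ for their norms and for the associated operator norms. We use two elementary facts.

* The norm of a matrix is at most the sum, over its diagonals, of the largest modulus of an entry on that diagonal.
* If $f$ is entire and $|A|,|B|\le R$, then $|f(A)-f(B)|\le C(f,R)|A-B|$, independently of the dimension.

A *block* is a pair $(K,t)$, where $K$ is a coordinate space and $t$ is a nilpotent operator on $K$ with a cyclic vector. If $d=\dim K$, a cyclic vector identifies $K$ with $\mathbb K[z]/(z^d)$ and $t$ with multiplication by $z$. In particular, $\ker t^j=\operatorname{ran}t^{d-j}$ for $0\le j\le d$. Put
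$$\mathcal I(t)=t^2\mathbb K[t].$$
Let $J_L$ denote the nilpotent forward shift on $\ell_r^L$.

### 2.1. Prescribing an exponential

The first lemma is in the spirit of the Hilbert space theory of limits of nilpotent operators [2].

**Lemma 3.** *Let $M$ be a cyclic operator on a coordinate space $K$, with spectral radius less than $1$. For every $\eta>0$ there is a block $(K\oplus\ell_r^L,N)$, $L\ge1$, with $|N-M\oplus J_L|<\eta$.*

*Proof.* A fixed change of basis in $K$ changes operator norms on $K\oplus\ell_r^L$ by a factor bounded independently of $L$. So we may assume that $M$ is the companion matrix of
$$\chi(z)=\sum_{i=0}^d f_iz^{d-i},\qquad f_0=1.$$
The polynomial $\sum f_iw^i$ has no zero in the closed unit disc. Hence the coefficients of its reciprocal $\sum g_iw^i$ decay geometrically.

Put $n=d+L$ and $s_k=(n-k)/L$ for $d\le k\le n$. In $\mathbb K[z]/(z^n)$ define
$$p_k=z^k\quad(0\le k<d),\qquad p_k=\sum_{i=0}^d f_is_k^iz^{k-i}\quad(d\le k\le n).$$
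Then $p_0,\dots,p_{n-1}$ is a basis, $p_d=\chi$ and $p_n=0$. For $d\le k<n$,
$$zp_k-p_{k+1}=\sum_{i=1}^df_i(s_k^i-s_{k+1}^i)z^{k+1-i}.$$
Let $V$ be the matrix whose columns are $p_0,\dots,p_{n-1}$ in the monomial basis. In the basis $(p_k)$, multiplication by $z$ has matrix
$$M\oplus J_L+E_0+V^{-1}G. \tag{1}$$
Here $E_0$ is the matrix unit sending coordinate $d-1$ to coordinate $d$. The matrix $G$ has at most $d$ non-zero diagonals, with entries $O(1/L)$.

We claim that $|V^{-1}|$ stays bounded as $L\to\infty$. We have $V=\begin{pmatrix}I&B\\0&V_0\end{pmatrix}$, with $|B|$ bounded and $(V_0)_{k-i,k}=f_is_k^i$. Define an upper triangular matrix $W$ by $W_{k-i,k}=g_is_k^i$. Then $|W|\le\sum|g_i|$, and
$$(V_0W)_{k-i,k}=\sum_{a+b=i}f_ag_bs_{k-b}^as_k^b.$$
Replacing $s_{k-b}$ by $s_k$ gives the entries of the identity matrix. Since $|s_{k-b}^a-s_k^a|\le ab/L$,
$$|V_0W-I|\le L^{-1}\sum_{a,b}ab|f_a||g_b|.$$
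This proves the claim, so $|V^{-1}G|=O(1/L)$.

Now conjugate (1) by $I\oplus L^{-1/2}I$. The first term is unchanged, the second becomes $L^{-1/2}E_0$, and the third has norm $O(L^{-1/2})$. The resulting matrix is cyclic and nilpotent. ∎

**Lemma 4.** *Let $(K,t)$ be a block, let $q\in\mathbb K[z]$ satisfy $q(0)=0$, and let $\varepsilon>0$. There are a block $(K\oplus\ell_r^L,s)$ with $L\ge1$, a non-zero integer $c$ of prescribed sign, and an operator $U_0$ on $\ell_r^L$ such that*
$$|s-t\oplus0|<\varepsilon,\qquad |e^{cs}-(I+q(t))\oplus U_0|<\varepsilon,\qquad |U_0|\le3.$$

*Proof.* Choose a set $\Sigma\subset2\pi i\mathbb Z$ with $\dim K$ elements, invariant under conjugation. Choose $\theta>1$ so large that $\Sigma$ lies in the open disc $\mathcal D$ with centre $1-\theta$ and radius $\theta$. Choose $a\in(1-e^{1-\theta},1)$, and put
$$f_1(w)=1-\theta+\theta w,\qquad f_2(w)=\log(1+aw).$$
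For every shift $J=J_L$,
$$|f_1(J)|\le2\theta,\quad |f_2(J)|\le-\log(1-a),\quad |e^{f_1(J)}|\le e,\quad |e^{f_2(J)}|\le2. \tag{2}$$

Work in a basis $v,tv,t^2v,\dots$ of $K$, and let $M_c$ be the companion matrix of $\prod_{\lambda\in\Sigma}(z-\lambda/c)$. Then $M_c\to t$ as $|c|\to\infty$. Also $e^{cM_c}=I$, because $cM_c$ has distinct eigenvalues in $2\pi i\mathbb Z$. For large $|c|$, put
$$B_c=cM_c+\log(I+q(M_c)),$$
with the logarithm defined by its power series. As $|c|\to\infty$,
$$B_c/c\to t,\qquad e^{B_c}=I+q(M_c)\to I+q(t),$$
and the eigenvalues of $B_c$ tend to the points of $\Sigma$.

Fix $c$ of the prescribed sign and so large that:

* both displayed limits are attained to within $\varepsilon/2$;
* $(2\theta-\log(1-a))/|c|<\varepsilon/2$;
* the eigenvalues of $B_c$ are distinct and lie in $\mathcal D$.

Lemma 3 applies to $f_1^{-1}(B_c)$. Applying $f_1$ to its output gives a cyclic operator $B'$, with sole eigenvalue $1-\theta$, as close as we wish to $B_c\oplus f_1(J_{L_1})$.

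Next put $M=(e^{B'}-I)/a$. Its spectral radius is less than $1$ and $f_2(M)=B'$, so $M$ is cyclic. Lemma 3 gives a cyclic nilpotent $N$ with $|N-M\oplus J_{L_2}|<\eta$. The powers of $M\oplus J_{L_2}$ are bounded by a constant $\kappa$ independent of $L_2$. Therefore
$$|N^j-(M\oplus J_{L_2})^j|\le\kappa\big((1+\kappa\eta)^j-1\big).$$
The power series of $f_2$ has radius of convergence $1/a>1$. Thus, for small $\eta$, the operator $B''=f_2(N)$ is as close as we wish to $B'\oplus f_2(J_{L_2})$. It is cyclic and nilpotent, since $f_2(0)=0$ and $f_2'(0)\neq0$.

So $B''$ can be taken arbitrarily close to $B_c\oplus f_1(J_{L_1})\oplus f_2(J_{L_2})$, whose norm is bounded independently of $L_1,L_2$. By (2), we may take $s=B''/c$ and $U_0=e^{f_1(J_{L_1})}\oplus e^{f_2(J_{L_2})}$. All the matrices are real when $\mathbb K=\mathbb R$. ∎

### 2.2. Splitting

The summands of $K^D$, $D\geq2$, are called *slots*. The first slot is labelled $-$ and the last is labelled $+$. We write:

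* $v_\pm\in K$ for the components of $v$ in these two slots;
* $[b]_\pm$ for the vector equal to $b$ in slot $\pm$ and zero elsewhere;
* $A^\pm$ for the operator $v\mapsto[Av_\pm]_\pm$.

The next lemma is a version of the step of [10], as presented in [6, 16]. The use of companion matrices to keep it real follows Badea [6].

**Lemma 5.** *For every block $(K,t)$ and $\varepsilon>0$, there are a block $(K^D,s)$, operators $W_\pm\in\mathcal I(s)$ and an integer $k\ge1$ such that*
$$|s-t\oplus\dots\oplus t|<\varepsilon,\qquad |W_\pm-(t^2)^\pm|<\varepsilon,$$
$$\operatorname{ran}s^k\subset\{v:v_-=0\},\qquad [K]_+\subset\operatorname{ran}s^{k(k-1)+2}.$$

*Proof.* Identify $K$ with $R=\mathbb K[z]/(z^d)$. For an integer $m\ge d^2$, write $(1-u^2)^{-1/m}=\sum a_iu^i$. Then $a_0=1$, and $a_i\to0$ as $m\to\infty$ for each $i\ge1$. Put
$$P(\lambda)=\sum_{i=0}^da_iz^i\lambda^{d-i}\in R[\lambda],\qquad D=md+2.$$
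Since $z^d=0$, we have $P=\lambda^d(1-z^2/\lambda^2)^{-1/m}$. Hence
$$(\lambda+z)P^m(\lambda-z)=\lambda^D.$$

The following monic polynomials form an $R$-basis of $R[\lambda]/(\lambda^D)$:
$$p_0=1,\qquad p_{1+jd+i}=(\lambda+z)P^j\lambda^i\quad(0\le j<m,\ 0\le i<d),\qquad p_{D-1}=(\lambda+z)P^m.$$
They satisfy $\lambda p_l=p_{l+1}$, with these exceptions:
$$\lambda p_0=p_1-zp_0,\qquad \lambda p_{D-1}=zp_{D-1},$$
$$\lambda p_l=p_{l+1}-\sum_{i=1}^da_iz^ip_{l+1-i}\qquad(l=d,2d,\dots,md).$$

For $\kappa>0$, identify $(v_l)\in K^D$ with $\sum v_l\kappa^{-l}p_l$. Multiplication by $z$ becomes $t\oplus\dots\oplus t$. Multiplication by $\lambda$ becomes
$$H=t^+-t^-+\kappa\,(\text{forward shift of the slots})+G.$$
Here $G$ acts separately on the $m$ groups of $d$ interior slots, and $|G|\le\sum_{i=1}^d|a_i|\kappa^{1-i}|t|^i$. Taking $\kappa$ small and then $m$ large makes $H$ arbitrarily close to $t^+-t^-$.

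Now use the $\mathbb K$-basis $z^i\lambda^j$, $0\le i<d$, $0\le j<D$. For $\eta>0$, define
$$s(z^i\lambda^j)=z^{i+1}\lambda^j\quad(i<d-1),\qquad s(z^{d-1}\lambda^j)=\eta\lambda^{j+1}.$$
Then $s$ is cyclic and nilpotent, $s^d=\eta H$, and $s\to t\oplus\dots\oplus t$ as $\eta\to0$. Thus $W_\pm=\frac12(H^2\pm sH)$ belongs to $\mathcal I(s)$, and both norm estimates can be achieved.

Finally, $(Hv)_-=-tv_-$ and $H[b]_+=[tb]_+$. With $k=d^2$, it follows that
$$\operatorname{ran}s^k=\operatorname{ran}H^d\subset\{v_-=0\},\qquad [K]_+\subset\ker H^d=\operatorname{ran}s^{dD-k}.$$
Since $m\ge d^2$, we have $dD-k\ge k(k-1)+2$. ∎

### 2.3. The combined step

An *extension* of $K$ is a space $K'=K^D\oplus\ell_r^L$ with $D\ge2$ and $L\ge1$. We call the last summand the *reserve*, and keep the notation for the slots of $K^D$. For an operator $A$ on $K$, put $A^\#=A\oplus\dots\oplus A\oplus0$.

**Proposition 6.** *Given a block $(K,t)$, a polynomial $q$ with $q(0)=0$, a sign, and $\varepsilon>0$, there is a block $(K',t')$ on an extension of $K$ with the following properties.*

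* **(S1)** *$|t'-t^\#|\le\varepsilon$.*
* **(S2)** *There are a non-zero integer $c$ of the given sign and an operator $U$ on the reserve, extended by zero, with $|U|\le4$ and $|e^{ct'}-I-q(t)^\#-U|\le\varepsilon$.*
* **(S3)** *For some $k\ge1$, $\operatorname{ran}t'^k\subset\{v_-=0\}$ and $[K]_+\subset\operatorname{ran}t'^{\,k(k-1)+2}$.*
* **(S4)** *There are linear maps $\Phi_\pm:\mathcal I(t)\to\mathcal I(t')$ with $|\Phi_\pm(A)-A^\pm|\le\varepsilon|A|$.*

*Proof.* Apply Lemma 4 with tolerance $\varepsilon_1$, and then apply Lemma 5 to its output with tolerance $\varepsilon_2$. In the resulting space $(K\oplus\ell_r^L)^D$, take the copies of $K$ as slots and everything else as the reserve. Then (S3) holds.

Let $U$ be the direct sum of $D$ copies of $U_0-I$. On the basis $t^2,\dots,t^{d-1}$ of $\mathcal I(t)$, where $d=\dim K$, define $\Phi_\pm(t^{j+2})=t'^jW_\pm$. Choosing first $\varepsilon_1$ and then $\varepsilon_2$ sufficiently small gives (S1), (S2) and (S4). ∎

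## 3. Lipschitz controls and the tower

We use the following product rule. Suppose that a scalar Lipschitz function $f$ vanishes outside a set $S$, and that $g$ is bounded and Lipschitz on $S$. Then $fg$, extended by zero, satisfies
$$\operatorname{Lip}(fg)\le\operatorname{Lip}(f)\sup_S|g|+\sup|f|\operatorname{Lip}(g|_S). \tag{3}$$

The next lemma is related to Whitney's spectral theorem [19]. Its point is that the error has a small Lipschitz constant as well as a small supremum.

**Lemma 7 (division).** *Let $R=\mathbb K[z]/(z^d)$, with any norm. Let $\mathcal C\subset R$ be compact and disjoint from $z^kR$. For every $\eta>0$ there is a Lipschitz map $a:\mathcal C\to R$ such that*
$$v\longmapsto a(v)v-z^{k(k-1)}$$
*has supremum norm and Lipschitz constant less than $\eta$.*

*Proof.* Let $\mathcal L$ be the algebra of Lipschitz maps $\mathcal C\to R$, with norm $\sup+\operatorname{Lip}$. Let $\mathcal J$ be the closure of the ideal generated by the map $v\mapsto v$. Put $\mathcal C_j=\mathcal C\cap z^jR$. We prove by induction on $j$:

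> If a scalar Lipschitz function $f$ vanishes on a neighbourhood of $\mathcal C_j$ in $\mathcal C$, then $fz^{j(j-1)}\in\mathcal J$.

The case $j=0$ is trivial. The case $j=k$, $f=1$ is the lemma.

Assume the assertion for $j$. Write $v=\sum v_iz^i=h+z^jw$, where
$$h=\sum_{i<j}v_iz^i,\qquad w=\sum_{i\ge j}v_iz^{i-j}.$$
Both are linear functions of $v$. Choose a Lipschitz function $\varphi:R\to[0,1]$ equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$. Put $\varphi_\delta=\varphi(h/\delta)$. By the induction hypothesis,
$$(1-\varphi_\delta)z^{j(j-1)}\in\mathcal J. \tag{4}$$

We have $\varphi_\delta h^2=\delta^2\Psi(h/\delta)$, where $\Psi(u)=\varphi(u)u^2$ is bounded and Lipschitz. Hence $\varphi_\delta h^2\to0$ in $\mathcal L$ as $\delta\to0$. Multiplying (4) by $h^2$ and passing to the limit gives $h^2z^{j(j-1)}\in\mathcal J$. Since $z^{2j}w^2-h^2=v(z^jw-h)\in\mathcal J$, we obtain
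$$w^2z^{j(j+1)}\in\mathcal J. \tag{5}$$

Let $f$ vanish near $\mathcal C_{j+1}$. By compactness, for small $\delta$ the coefficient $v_j$ does not vanish on $\operatorname{supp}f\cap\{|h|\le2\delta\}$. On this compact set, $w$ is invertible in $R$ and $w^{-2}$ is Lipschitz. Thus $f\varphi_\delta w^{-2}\in\mathcal L$ by (3).

Now (5) gives $f\varphi_\delta z^{j(j+1)}\in\mathcal J$, while (4) gives $f(1-\varphi_\delta)z^{j(j+1)}\in\mathcal J$. Adding them completes the induction. ∎

A *control* on a block $(K,t)$ is a compactly supported Lipschitz map $A:K\to\mathcal I(t)$. It has *size at most* $\Lambda$ if $\sup|A|\le\Lambda$, $\operatorname{Lip}A\le\Lambda$, and $A(v)=0$ for $|v|>\Lambda$. Put
$$F_A(v)=A(v)v.$$

For an extension $K'$ of $K$ and a map $F:K\to K$, define $F^\natural:K'\to K'$ by
$$F^\natural(v)=[F(v_+)]_++\tfrac12[F(2v_-)]_-.$$
Since the slots form an $\ell_r$-sum, $\operatorname{Lip}F^\natural\le\operatorname{Lip}F$.

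We now build the tower. Put $\gamma_n=4^{-n}$. Fix a sequence $(q_n,\sigma_n)_{n\ge1}$ listing infinitely often each pair $(q,\sigma)$, where $\sigma$ is a sign and $q$ is a polynomial with $q(0)=0$ and coefficients in $\mathbb K\cap(\mathbb Q+i\mathbb Q)$.

Once a block $(K_n,t_n)$ of dimension $d_n$ is constructed, choose $B_n\ge1$ such that every $A\in\mathcal I(t_n)$ can be written as
$$A=\sum_{2\le j<d_n}a_jt_n^j,\qquad \sum|a_j|\le B_n|A|. \tag{6}$$
The construction will also produce integers $c_n$. Let $\mathcal F_n$ be the finite set of functions consisting of $z,q_1,\dots,q_{n+1}$ and, for $1\le m\le n$,
$$e^{c_mz}-1,\qquad (mz)^{d_m},\qquad B_mz^j\quad(2\le j<d_m).$$
These sets increase with $n$. Their members are entire and vanish at $0$.

**Proposition 8.** *There are blocks $(K_n,t_n)$, numbers $\Lambda_n\ge1$, and non-zero integers $c_n$ of sign $\sigma_n$, such that $(K_0,t_0)=(\mathbb K,0)$ and, for $n\ge1$, $K_n$ is an extension of $K_{n-1}$ and the following hold.*

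**(T1)** *$|f(t_n)-f(t_{n-1})^\#|\le\gamma_n$ for all $f\in\mathcal F_{n-1}$.*

**(T2)** *$|e^{c_nt_n}-I-q_n(t_{n-1})^\#-U_n|\le\gamma_n$, where $U_n$ acts only on the reserve and $|U_n|\le4$.*

**(T3)** *Let $u\in K_n$ and $b\in K_{n-1}$ satisfy $|u|,|b|\le2^n$ and $|u_-|\ge1$. There is a control $A$ on $K_n$ of size at most $\Lambda_n$ such that*
$$|F_A(u)-[b]_+|\le\gamma_n,\qquad \operatorname{Lip}F_A\le\frac{2|b|}{|u_-|}+\gamma_n.$$

**(T4)** *For every control $A$ on $K_{n-1}$ of size at most $\Lambda_{n-1}$, there is a control $A'$ on $K_n$ of size at most $\Lambda_n$ such that*
$$\sup|A'|\le\sup|A|+\gamma_n,\qquad \operatorname{Lip}F_{A'}\le\operatorname{Lip}F_A+\gamma_n,$$
$$|F_{A'}(v)-F_A^\natural(v)|\le\gamma_n\qquad(|v|\le2^n).$$

*Proof.* Put $\Lambda_0=1$, and suppose that level $n-1$ is constructed. Write $\Lambda=\Lambda_{n-1}$ and $R=3\Lambda^2/\gamma_n$, so that $R\ge2^n$. Apply Proposition 6 with $q_n$, $\sigma_n$ and a tolerance
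$$\varepsilon\le\frac{\gamma_n}{24\Lambda R}$$
small enough to give (T1). Then (T2) also holds.

*Verification of (T4).* Given $A$, put
$$B(v)=\Phi_+(A(v_+))+\Phi_-(A(2v_-)),\qquad B^0(v)=A(v_+)^++A(2v_-)^-.$$
Then $B^0(v)v=F_A^\natural(v)$, $\sup|B^0|\le\sup|A|$ and $\operatorname{Lip}B^0\le2\Lambda$. By (S4), the difference $G=B-B^0$ satisfies
$$\sup|G|\le2\varepsilon\Lambda,\qquad \operatorname{Lip}G\le3\varepsilon\Lambda.$$
Let $\chi(v)=\min(1,\max(0,2-|v|/R))$ and $A'=\chi B$. This is a control of size at most $2R$, and $\sup|A'|\le\sup|A|+\gamma_n$. Moreover,
$$F_{A'}(v)=\chi(v)F_A^\natural(v)+G(v)\big(\chi(v)v\big).$$

Since $\sup|F_A^\natural|\le\frac32\Lambda^2$, the first term has Lipschitz constant at most $\operatorname{Lip}F_A+\gamma_n/2$. It equals $F_A^\natural(v)$ when $|v|\le2^n$.

The map $v\mapsto\chi(v)v$ is bounded by $2R$ and is 3-Lipschitz. So the second term has supremum at most $4\varepsilon\Lambda R\le\gamma_n$ and Lipschitz constant at most $6\varepsilon\Lambda(R+1)\le\gamma_n/2$. This proves (T4), provided $\Lambda_n\ge2R$.

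*Verification of (T3).* Identify $K_n$ with $\mathbb K[z]/(z^{d_n})$, and take $k$ from (S3). The compact set
$$\mathcal C=\{v:|v|\le2^{n+1},\ |v_-|\ge\tfrac12\}$$
is disjoint from $z^kK_n$. Let $a$ be given by Lemma 7, with a tolerance $\eta$ to be chosen. By (S3), we can write $[b]_+=\beta_bz^{k(k-1)}$, where $\beta_b\in z^2K_n$ depends linearly on $b$.

For $u,b$ as in (T3), put
$$\theta(v)=\max\big(0,\,1-2|v-u|/|u_-|\big).$$
This function is supported in $\mathcal C$. It satisfies $\theta(u)=1$ and $\operatorname{Lip}\theta\le2/|u_-|\le2$. Let $A(v)$ be multiplication by $\theta(v)\beta_ba(v)$, with $A(v)=0$ outside $\mathcal C$. Then $A$ is a control, and
$$F_A(v)=\theta(v)[b]_++\theta(v)\beta_b\big(a(v)v-z^{k(k-1)}\big).$$
By (3), a sufficiently small $\eta$ makes the supremum and the Lipschitz constant of the last term at most $\gamma_n$, simultaneously for all admissible $u,b$. This gives both inequalities in (T3).

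With this $a$ fixed, (3) also bounds the size of $A$ independently of $u,b$. Choose $\Lambda_n$ larger than that bound and than $2R$. ∎

## 4. The operator on $X$

Define $\iota:K_{n-1}\to K_n$ by
$$\iota b=[b]_++\tfrac12[b]_-.$$
Then $|\iota b|=\rho|b|$, where $\rho=|(1,\frac12)|\in[1,\frac32]$. Also $A^\#\iota=\iota A$.

For $n\ge1$, choose a unit coordinate vector $o_n$ in the reserve of $K_n$. Let $Z_n$ be the span of all coordinate vectors of $K_n$ other than $o_n$ and those in slot $+$. Put $Z_0=K_0$. For $n\ge1$, slot $-$ is contained in $Z_n$, and we have the algebraic direct sum
$$K_n=\iota K_{n-1}\oplus Z_n\oplus\mathbb Ko_n. \tag{7}$$

Choose a subsequence of the summands in (H) so that the $n$-th contains $Z_n$ as a proper coordinate subspace. Then $Z=(\bigoplus_{n\ge0}Z_n)_E$, formed with the corresponding subsequence of the basis of $E$, has an infinite-dimensional complement $Y$ in $X$. After an equivalent renorming, $X=Z\oplus_1Y$. Take an Ovsepian–Pełczyński system $(y_n,y_n^*)$ in $Y$.

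Write each $\xi\in X$ as $\xi=\sum_{n\ge0}x_n+y$, with $x_n\in Z_n$ and $y\in Y$. Put
$$\tau_n(\xi)=\Big\|\sum_{k>n}x_k\Big\|,$$
which decreases to $0$. The definition of the norm of $Z$ gives $\|x\|=|x|$ for $x\in Z_n$, and
$$w_k\in Z_k,\quad |w_k|\le L|x_k|\ \ (k>n)\quad\Longrightarrow\quad\Big\|\sum_{k>n}w_k\Big\|\le L\tau_n(\xi). \tag{8}$$

Define $j_n:K_n\to X$ and $P_n:X\to K_n$ recursively. Let $j_0$ be the inclusion of $Z_0$, let $P_0\xi=x_0$, and set
$$j_n(\iota b+x+\alpha o_n)=j_{n-1}b+x+\alpha y_n,\qquad P_n\xi=\iota P_{n-1}\xi+x_n+y_n^*(y)o_n.$$
Then $P_nj_n=I$. The ranges of the $j_n$ increase and have dense union. If $\xi\ne0$, then $P_n\xi\neq0$ for some $n$.

In the decomposition (7) of a vector $v$, we have $b=v_+$ and $|v-\iota v_+|\le\frac32|v|$. Induction therefore gives
$$\|j_nv\|\le3(n+1)|v|,\qquad |P_n\xi|\le C(n+1)(\tfrac32)^n\|\xi\|. \tag{9}$$
Here and below, $C$ denotes constants independent of $n$.

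For an operator $A$ on $K_n$ and $k>n$, let $A^{(k)}$ be the operator on $K_k$ obtained by iterating $\#$. It has norm $|A|$, preserves each slot and vanishes on the reserve. In particular, it preserves $Z_k$. Define
$$\widehat A\xi=j_nAP_n\xi+\sum_{k>n}A^{(k)}x_k.$$
The map $A\mapsto\widehat A$ is linear and multiplicative. Since $A^\#\iota=\iota A$ and $A^\#o_{n+1}=0$, we have $\widehat{A^\#}=\widehat A$. By (8) and (9),
$$\|\widehat A\|\le C2^n|A|,\qquad \|\widehat A\xi-j_nAP_n\xi\|\le|A|\,\tau_n(\xi). \tag{10}$$
The second estimate has no factor growing with $n$, which is essential below.

By (T1) and (10), the operators $\widehat{t_n}$ converge in norm. Let $Q$ be their limit. For $f\in\mathcal F_n$ we have $\widehat{f(t_k)}=f(\widehat{t_k})\to f(Q)$. Summing (T1) over $k>n$ yields
$$\|f(Q)-\widehat{f(t_n)}\|\le C2^{-n}\qquad(f\in\mathcal F_n). \tag{11}$$

Taking $f=(nz)^{d_n}$ gives $\|(nQ)^{d_n}\|\le1$ for large $n$. Thus $Q$ is quasinilpotent.

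Taking $f=B_nz^j$ and using (6), we find for every $A\in\mathcal I(t_n)$ a polynomial $p_A$, with $p_A(0)=0$, such that
$$\|p_A(Q)-\widehat A\|\le C2^{-n}|A|. \tag{12}$$

## 5. Every non-zero vector is cyclic

**Proposition 9.** *For every $\xi\ne0$, the subspace $\mathcal M=\overline{\{p(Q)\xi:p\in\mathbb K[z],\ p(0)=0\}}$ equals $X$.*

*Proof.* Write $u_n=P_n\xi$ and $\tau_n=\tau_n(\xi)$. Then
$$(u_n)_+=u_{n-1},\qquad (u_n)_-=\tfrac12u_{n-1}+(x_n)_-. \tag{13}$$

**Step 1: the minus components are large.** By (13),
$$|u_n|\ge|u_{n-1}|,\qquad |u_n|\ge\rho|u_{n-1}|-|x_n|.$$
The first inequality gives $\delta>0$ such that $|u_n|\ge2\delta$ for all large $n$. If $\rho>1$, then eventually $|x_n|\le(\rho-1)\delta$, and the second inequality gives
$$|u_n|-\delta\ge\rho(|u_{n-1}|-\delta).$$
So $\liminf\rho^{-n}|u_n|>0$, whether $\rho=1$ or $\rho>1$. Since $|x_n|\to0$, (13) implies $\liminf\rho^{-n}|(u_n)_-|>0$.

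Multiplying $\xi$ by a positive scalar does not change $\mathcal M$. Using also (9), we may therefore assume that, for some $n_0\geq1$,
$$|(u_n)_-|\ge\rho^n,\qquad |u_n|\le2^n\qquad(n\ge n_0). \tag{14}$$

**Step 2: the plus slots lie close to $\mathcal M$.** We claim that, for $n\ge n_0$ and $b\in K_{n-1}$ with $|b|\le2^n$,
$$\operatorname{dist}(j_n[b]_+,\mathcal M)\le2\rho^{-n}|b|\,\tau_n+C_\xi2^{-n}, \tag{15}$$
where $C_\xi$ is independent of $n$ and $b$.

Let $A_n$ be the control given by (T3) for $u_n$ and $b$. Apply (T4) repeatedly to obtain controls $A_k$ on $K_k$ for $k>n$. Write $F_k=F_{A_k}$. For all $k\ge n$,
$$\sup|A_k|\le\Lambda_n+1,\qquad \operatorname{Lip}F_k\le L:=2\rho^{-n}|b|+\sum_{i\ge n}\gamma_i.$$

For $k>n$, (13) gives
$$F_{k-1}^\natural(u_k)=\iota F_{k-1}(u_{k-1})+w_k,$$
where
$$w_k=\tfrac12\Big[F_{k-1}\big(u_{k-1}+2(x_k)_-\big)-F_{k-1}(u_{k-1})\Big]_-.$$
Thus $w_k\in Z_k$ and $|w_k|\le L|x_k|$. By (T4), (14) and (9),
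$$\|j_kF_k(u_k)-j_{k-1}F_{k-1}(u_{k-1})-w_k\|\le3(k+1)\gamma_k.$$
Sum over $n<k\le N$, and use (8) and (T3). For every $N\ge n$ we get
$$\|j_NF_N(u_N)-j_n[b]_+\|\le L\tau_n+\sum_{k\ge n}3(k+1)\gamma_k. \tag{16}$$

Now put $S_N=A_N(u_N)\in\mathcal I(t_N)$. Then $S_Nu_N=F_N(u_N)$ and $|S_N|\le\Lambda_n+1$. By (10) and (12),
$$\|p_{S_N}(Q)\xi-j_NF_N(u_N)\|\le(\Lambda_n+1)\big(C2^{-N}\|\xi\|+\tau_N\big).$$
With $n$ fixed, the right side tends to $0$ as $N\to\infty$. Since $p_{S_N}(Q)\xi\in\mathcal M$, (16) implies (15).

**Step 3: decomposition into plus slots.** Fix $l\ge0$ and $b\in K_l$. Take $m\ge\max(l,n_0)$ so large that $\rho^m|b|\le2^m$. Define $h_n\in K_n$, for $n\ge m$, by
$$h_m=\iota^{m-l}b,\qquad h_n=\tfrac12[h_{n-1}]_-\quad(n>m).$$
Then $|h_n|\le2^{m-n}\rho^m|b|$, and $\iota h_{n-1}=[h_{n-1}]_++h_n$. Consequently, for $M>m$,
$$j_lb=\sum_{n=m+1}^Mj_n[h_{n-1}]_++j_Mh_M.$$
Since $h_M\in Z_M$, we have $\|j_Mh_M\|=|h_M|\to0$. Applying (15) to each term of the sum gives
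$$\operatorname{dist}(j_lb,\mathcal M)\le4|b|\tau_m+C_\xi2^{-m}.$$
Let $m\to\infty$. Then $j_lb\in\mathcal M$, and such vectors are dense in $X$. ∎

## 6. Proof of Theorem 1

Put $T=e^Q$. Apply (11) to $e^{c_nz}-1\in\mathcal F_n$ and to $q_n\in\mathcal F_{n-1}$. Together with (T2) and (10), this gives
$$\|T^{c_n}-I-q_n(Q)-\widehat{U_n}\|\le C2^{-n}. \tag{17}$$

The operator $U_n$ vanishes on $\iota K_{n-1}$. Its range lies in $Z_n\oplus\mathbb Ko_n$, where $j_n$ has norm at most $2$. Hence, for every $\xi\in X$,
$$\|\widehat{U_n}\xi\|\le8\big(|x_n|+|y_n^*(y)|\big)+4\tau_n(\xi)\longrightarrow0. \tag{18}$$

Fix a pair $(q,\sigma)$ from our list, and let $n\to\infty$ through the indices at which it occurs. By (17) and (18),
$$T^{c_n}\xi\longrightarrow\xi+q(Q)\xi,$$
and all these $c_n$ have sign $\sigma$. Thus the closures of both the forward and the backward orbit of $\xi$ contain $\xi+\mathcal M$. If $\xi\ne0$, this set is $X$ by Proposition 9.

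Finally, suppose that $X$ is reflexive. Let $(\xi_n)$ be a bounded sequence. By the estimate in (18), the sequence $\widehat{U_n}\xi_n$ is bounded. Also $P_k\widehat{U_n}=0$ for $k<n$. The maps $P_k$ separate points, so the only weak cluster point of $\widehat{U_n}\xi_n$ is $0$. By reflexivity, this sequence is weakly null.

Since $(\xi_n)$ was arbitrary, $\|\widehat{U_n}^*\zeta\|\to0$ for every $\zeta\in X^*$. Taking adjoints in (17), both orbit closures of $\zeta$ under $T^*$ contain
$$\zeta+\overline{\{p(Q^*)\zeta:p(0)=0\}}.$$
If $\zeta\ne0$, Proposition 9 shows that no non-zero vector of $X=X^{**}$ annihilates this last subspace. The subspace is therefore $X^*$. ∎

## 7. Proof of Corollary 2

**(1)** The spaces $\ell_p=(\bigoplus\ell_p^n)_{\ell_p}$ and $c_0=(\bigoplus\ell_\infty^n)_{c_0}$ have the form (H). By Sobczyk's theorem, every copy of $c_0$ in a separable space is complemented [1]. The spaces $L_p(\mu)$ and the Schatten class $S_p$ contain complemented copies of $\ell_p$. Lacunary series give a complemented copy of $\ell_2$ in $H^p$. The spaces $C(K)$ and the disc algebra contain $c_0$.

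**(2)** By Pełczyński's theorem, every infinite-dimensional closed subspace of $\ell_p$ contains a complemented copy of $\ell_p$. By the Kadec–Pełczyński theorem, every such subspace of $L_p$, $2\le p<\infty$, contains a complemented copy of $\ell_2$ or $\ell_p$. See [1] for both results.

**(3)** Renorm $X$ so that its basis is 1-symmetric. Since $X$ is superreflexive, its Boyd indices lie in $(1,\infty)$ [15, §2.b]. Boyd's interpolation theorem [8] then gives $1<p_0<p_1<\infty$ such that a matrix bounded on $\ell_{p_0}$ and $\ell_{p_1}$ is bounded on $X$, with a corresponding norm estimate.

Partition the basis into groups indexed by $\{-1,1\}^n$, $n\ge1$. In the $n$-th group, let $R_n$ be the span of the $n$ Rademacher functions, with the Euclidean norm on coefficients. Let $\Pi_n$ be the orthogonal projection onto $R_n$.

By Khintchine's inequality, the operators $\bigoplus A_n\Pi_n$, where each $A_n$ is a contraction of $R_n$, are uniformly bounded on $\ell_{p_0}$ and $\ell_{p_1}$. They are therefore uniformly bounded on $X$. Taking $A_n=I$ shows that the closed span of the $R_n$ is complemented. Taking isometries that move given vectors to multiples of the first Rademacher functions shows that this span has the form (H), with $r=2$.

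**(4)** Let $\mathcal T$ be Tsirelson's space in the Figiel–Johnson form. By the blocking principle [9, Chapter II], $\mathcal T$ is isomorphic to the sum of its dyadic coordinate blocks with respect to a subsequence of its basis. These blocks are uniformly isomorphic to $\ell_1^{2^n}$. So Theorem 1 applies to $\mathcal T$ and, by reflexivity, also gives an operator on $\mathcal T^*$. ∎

**Remark.** Replacing $Q$ by $Q/j$ for a large integer $j$ gives examples arbitrarily close to the identity, as in Augé's theorem. Here, however, $T-I$ cannot be compact, because compact operators have invariant subspaces. I do not know whether an unconditional basis alone suffices for the conclusion of Theorem 1.

## References

1. F. Albiac and N. J. Kalton, *Topics in Banach Space Theory*, Springer, 2006.
2. C. Apostol, C. Foiaş and D. Voiculescu, *On the norm-closure of nilpotents II*, Rev. Roumaine Math. Pures Appl. 19 (1974).
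3. S. A. Argyros and R. G. Haydon, *A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem*, Acta Math. 206 (2011).
4. S. A. Argyros and P. Motakis, *A reflexive hereditarily indecomposable space with the hereditary invariant subspace property*, Proc. London Math. Soc. 108 (2014).
5. J.-M. Augé, *Linear operators with wild dynamics*, Proc. Amer. Math. Soc. 140 (2012).
6. C. Badea, *Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces*, arXiv:2612.11974.
7. C. Badea, F. Calderaro, W. Noor and L. Viana Reis, *Invariant convex sets for operators without non-trivial invariant subspaces*, arXiv:2612.15738.
8. D. W. Boyd, *Indices of function spaces and their relationship to interpolation*, Canad. J. Math. 21 (1969).
9. P. G. Casazza and T. J. Shura, *Tsirelson's Space*, Lecture Notes in Math. 1363, Springer, 1989.
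10. Claude (Anthropic), preprint and Lean formalisation of a Hilbert space operator without invariant subspaces, December 2026; cited through [6, 16].
11. P. Enflo, *On the invariant subspace problem for Banach spaces*, Acta Math. 158 (1987).
12. S. Grivaux and M. Roginskaya, *On Read's type operators on Hilbert spaces*, Int. Math. Res. Not. (2008).
13. S. Grivaux and M. Roginskaya, *A general approach to Read's type constructions of operators without non-trivial invariant closed subspaces*, Proc. London Math. Soc. 109 (2014).
14. P. Hájek and R. J. Smith, *Operator machines on directed graphs*, Integral Equations Operator Theory 67 (2010).
15. J. Lindenstrauss and L. Tzafriri, *Classical Banach Spaces II*, Springer, 1979.
16. D. Mathur and D. Gupta, *Quasinilpotent counterexamples to the invariant subspace problem on reflexive $L^p$ spaces*, arXiv:2612.12033.
17. R. I. Ovsepian and A. Pełczyński, *On the existence of a fundamental total and bounded biorthogonal sequence in every separable Banach space, and related constructions of uniformly bounded orthonormal systems in $L^2$*, Studia Math. 54 (1975).
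18. C. J. Read, *The invariant subspace problem for a class of Banach spaces, 2: hypercyclic operators*, Israel J. Math. 63 (1988).
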